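\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}

\title[Einstein submanifolds of projective space]{Complexified K\"ahler metrics and Einstein submanifolds of projective space:\\ surfaces, toric manifolds and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a holomorphic immersion of a compact complex manifold $M$ into $\PP^N$ we attach a domain $\Omega\subseteq M\times\overline M$ on which the induced K\"ahler metric becomes a holomorphic bilinear form. If the metric is Einstein, this form is nowhere degenerate, and its poles along the boundary of $\Omega$ determine the canonical class of $M$. We deduce that the only compact K\"ahler--Einstein surfaces in $\PP^N$, in any codimension, are $\PP^2$ and $\PP^1\times\PP^1$ in their standard embeddings. We also show that a toric K\"ahler--Einstein submanifold of any dimension is a product of projective spaces. This proves the homogeneity conjecture for K\"ahler--Einstein submanifolds of projective space in both cases.
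\end{abstract}

\maketitle

\section{Introduction}

The question which K\"ahler--Einstein metrics are induced by the Fubini--Study metric of a finite--dimensional projective space $\PP^N$ goes back to Calabi's work \cite{Ca} on isometric embeddings. Every flag manifold provides examples, see Takeuchi \cite{Ta}. Smyth \cite{Sm} and Chern \cite{Ch} proved that an Einstein hypersurface is linear or a quadric. Tsukada \cite{Ts} obtained the same conclusion in codimension two, and Hano \cite{Ha} for complete intersections. Hulin showed that Einstein germs extend to complete immersed submanifolds \cite{Hu1}, and that compact ones have positive Einstein constant \cite{Hu2}. The \emph{homogeneity conjecture} asserts that every compact K\"ahler--Einstein manifold with a holomorphic isometric immersion into some $\PP^N$ is a flag manifold. We refer to Loi and Zedda \cite{LZ} for a survey.

In arbitrary codimension, progress has relied on torus symmetry. For toric manifolds the conjecture predicts products of projective spaces. Manno and Salis proved this in dimension two \cite{MS1} and then in dimension at most six \cite{MS2}, see also Arezzo, Loi and Zuddas \cite{ALZ}. Di Scala and Sombra \cite{DS} confirmed it for several families of higher dimension. To our knowledge, the conjecture has remained open for toric manifolds in general and, without symmetry, already for surfaces.

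\medskip

In this paper we settle these two cases. Our starting point is an idea of Heins, Moucha, Roth and Sugawa \cite{HMRS}. They treat $z$ and $\overline z$ as independent variables and study the invariant derivatives of the disk and the sphere on their maximal domain, the complement of the curve $zw=1$ in $\PP^1\times\PP^1$. There the two classical metrics are traces of one nondegenerate holomorphic metric, and $z\mapsto z/(1-zw)$ is a coordinate which linearises the derivatives.

Every immersion $f\colon M\to\PP^N$ comes with such a domain $\Omega\subseteq M\times\overline M$, a holomorphic bilinear form $G$ on it, and a candidate for the linearising coordinates. In general $G$ degenerates along a hypersurface of $\Omega$ which is invisible on $M$. The Einstein equation rules this out. The divisor of $\det G$ then lies in the boundary of $\Omega$, and this expresses $-K_M$ as a combination of nef classes whose coefficients are pole orders. We prove that on a surface each of these orders is $2$ or $3$. Hence the surface contains no $(-1)$--curve, and the classification follows.

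\medskip

The argument uses only the nondegeneracy of $G$. Unlike the Einstein equation, this property passes to fixed point sets of isometries. It therefore applies to every two--dimensional face of a toric manifold, which leads to the toric theorem in all dimensions.

Several ingredients have predecessors. Polarizing a K\"ahler potential is Calabi's device \cite{Ca}, and the Jacobian of the resulting Bochner coordinates is the tool of \cite{Hu2}. For torus invariant metrics, nondegeneracy corresponds to the generalized Einstein condition of \cite{DS}, where restriction to faces is also used. What we add is the analysis of the boundary of $\Omega$, which requires no symmetry. We do not prove the conjecture for arbitrary manifolds of dimension three or more.

\medskip

The material is arranged as follows. Section \ref{sec:domain} introduces $\Omega$ and $G$, and Section \ref{sec:poles} relates the poles of $G$ to the Levi form of the boundary. Surfaces are classified in Section \ref{sec:surfaces}, see Theorem \ref{thm:KEsurface}. Section \ref{sec:toric} contains the toric case, Theorem \ref{thm:toric}, together with its local version and an extension to toric bundles over flag manifolds. The last section gives a criterion for homogeneity in any dimension and explains what is left open.

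\section{The domain $\Omega$ of a projective manifold}\label{sec:domain}

Throughout, $M$ is a connected compact complex manifold of dimension $n$ and $f\colon M\to\PP^N$ is a holomorphic immersion. Since $f$ is finite, $L:=f^*\mathcal O(1)$ is ample. We write $K$ for the canonical class of $M$ and $\equiv$ for numerical equivalence. A \emph{general} point of an irreducible variety is a point outside some proper algebraic subset.

The conjugate manifold $\overline M$ has the same points and the same analytic subsets as $M$, and its holomorphic functions are the conjugates of those on $M$. We put $X:=M\times\overline M$ and denote the diagonal by $\Delta$. Holomorphic coordinates on the two factors are called $z=(z_1,\dots,z_n)$ and $w=(w_1,\dots,w_n)$. We often use the identity principle: a meromorphic tensor on $X$ which is holomorphic near $\Delta$ and vanishes on $\Delta$ vanishes identically.

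\medskip

Write locally $f=[f_0:\dots:f_N]$ with holomorphic functions $f_a$ without common zeros. Let $f_a^*$ be the conjugate of $f_a$, regarded as a holomorphic function on $\overline M$. Then
\[
 h(z,w):=\sum_{a=0}^N f_a(z)f_a^*(w)
\]
is a holomorphic section of $L\boxtimes\overline L$ without zeros on $\Delta$. We denote its divisor by $D$ and set
\begin{equation}\label{eq:G}
 \Omega:=X\setminus D\,,\qquad
 G:=\partial_z\partial_w\log h=\Big(\frac{\partial^2\log h}{\partial z_j\,\partial w_k}\Big)_{j,k}\,.
\end{equation}
Changing the local lift of $f$ multiplies $h$ by a unit of the form $a(z)b(w)$. Hence $G$ is a global meromorphic pairing between $TM$ and $T\overline M$, and it is holomorphic on $\Omega$. Its determinant is a meromorphic section of $K_M\boxtimes K_{\overline M}$.

On $\Delta$, the matrix $G$ is that of the induced K\"ahler form $\kappa=i\partial\overline\partial\log\sum_a|f_a|^2$. In particular, $\det G$ has neither zeros nor poles on $\Delta$. The metric is Einstein, $\Ric\kappa=\lambda\kappa$ with $\lambda\in\mathbb R$, exactly if
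\begin{equation}\label{eq:Einstein}
 \partial_z\partial_w\log\det G=-\lambda G\qquad\text{on }\Delta\,.
\end{equation}

\begin{definition}[Regular immersions]
We call $f$ regular if $\det G$ has no zeros in $\Omega$.
\end{definition}

\begin{remark}
For the identity map of $\PP^1$ we have $h=1+zw$. After replacing $w$ by $-w$, the domain $\Omega$ is that of \cite{HMRS}. Up to sign, $G$ is their metric $(1-zw)^{-2}$, and $\partial_w\log h$ is their linearising coordinate $z/(1-zw)$, see \cite[Sections 4 and 6]{HMRS}. In general, $G$ is the Jacobian matrix of $z\mapsto\partial_w\log h(z,w)$. So $f$ is regular if and only if, for every $w$, this map is locally biholomorphic wherever it is defined.
\end{remark}

All divisors which we shall meet are disjoint from the diagonal. This has the following consequences.

\begin{lemma}\label{lem:divisor}
Let $E\subseteq X$ be a prime divisor with $E\cap\Delta=\emptyset$, and let $g$ be a reduced local equation of $E$.
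\begin{itemize}
\item[(a)] At a general point of $E$ we have $\partial_zg\ne0$ and $\partial_wg\neq0$.
\item[(b)] For every $w$, the restriction $E_w$ of $E$ to $M\times\{w\}$ is a nonzero effective divisor on $M$. Its numerical class is nef and independent of $w$. The same holds for the restriction $E^z$ of $E$ to $\{z\}\times\overline M$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\partial_wg$ vanishes on $E$. Then the projection $E\to M$ has rank $n-1$ at the smooth points of $E$, so $E=A\times\overline M$ for a hypersurface $A\subseteq M$. Such a set meets $\Delta$. This and the symmetric argument prove (a).

By (a), $E$ projects onto $\overline M$, so $E_w$ is not empty. It does not contain the point $w$, and is therefore a divisor. The $E_w$ form a connected family and so have the same class. Given an irreducible curve $C\subseteq M$, choose $w\in C$. Then $C\not\subseteq E_w$, and hence $E_w\cdot C\ge0$.
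\end{proof}

\begin{proposition}[Einstein implies regular]\label{prop:Einstein}
Suppose that $\Ric\kappa=\lambda\kappa$. Then $\operatorname{div}(\det G)=-\lambda D$. In particular, $f$ is regular.
\end{proposition}

\begin{proof}
Both sides of \eqref{eq:Einstein} are meromorphic tensors on $X$, so they agree on all of $X$. Let $E$ be a component of $D$ or of $\operatorname{div}(\det G)$. Then $E$ misses $\Delta$. Put $e:=\ord_Eh$ and $m:=-\ord_E\det G$. Near a general point of $E$,
\[
 G=-e\,\frac{\partial_zg\otimes\partial_wg}{g^2}+O\Big(\frac1g\Big)\,,\qquad
 \partial_z\partial_w\log\det G=m\,\frac{\partial_zg\otimes\partial_wg}{g^2}+O\Big(\frac1g\Big)\,.
\]
Lemma \ref{lem:divisor}(a) gives $m=\lambda e$.
\end{proof}

The advantage of regularity over the Einstein equation is that it is inherited by certain submanifolds.

\begin{proposition}[Fixed point sets]\label{prop:fixed}
Let $f$ be regular and let $\Gamma$ be a compact group of holomorphic isometries of $(M,\kappa)$. If $F$ is a connected component of positive dimension of the fixed point set of $\Gamma$, then $f|_F$ is regular.
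\end{proposition}

\begin{proof}
The set $F$ is a compact complex submanifold, and $T_zF$ consists of the $\Gamma$--invariant vectors of $T_zM$. The objects $h$ and $G$ of $f|_F$ are the restrictions of those of $f$. The group $\Gamma$ acts diagonally on $X$. It preserves $G$ on $\Delta$, and hence everywhere.

Let $(z,w)\in\Omega\cap(F\times\overline F)$, and suppose that $v\in T_zF$ is $G$--orthogonal to $T_w\overline F$. For $u\in T_w\overline M$ let $u_0\in T_w\overline F$ be its average over $\Gamma$. Then $G(v,u)=G(v,u_0)=0$. Since $f$ is regular, $v=0$.
\end{proof}

\section{Poles of the complexified metric}\label{sec:poles}

We now turn to the boundary of $\Omega$. Decompose $D=\sum_ie_iD_i$ into distinct prime divisors, with $e_i\ge1$, and put
\[
 m_i:=-\ord_{D_i}\det G\in\mathbb Z\,.
\]
Let $L_i$ and $L_i'$ be the numerical classes of $(D_i)_w$ and $(D_i)^z$, both regarded as divisors on $M$. By Lemma \ref{lem:divisor}, these classes are nef and nonzero.

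\begin{lemma}[The canonical class]\label{lem:classes}
If $f$ is regular, then
\begin{equation}\label{eq:classes}
 L\equiv\sum_ie_iL_i\qquad\text{and}\qquad -K\equiv\sum_im_iL_i\,.
\end{equation}
\end{lemma}

\begin{proof}
Restrict $h$ and $\det G$ to $M\times\{w\}$. Both are finite and nonzero at $(w,w)$, and by regularity the divisor of $\det G$ is $-\sum_i m_iD_i$.
\end{proof}

Let $g$ be a reduced local equation of $D_i$. At a general point of $D_i$, the \emph{Levi form} is the restriction of $\partial_z\partial_wg$ to $\ker\partial_zg\times\ker\partial_wg$. Replacing $g$ by another equation multiplies it by a unit. We denote its rank at a general point by $r_i$, so that $0\le r_i\le n-1$.

\begin{proposition}[Pole order and Levi rank]\label{prop:pole}
We have $m_i\le r_i+2$, with equality if and only if $G^{-1}$ has no pole along $D_i$. Equality holds whenever $r_i=n-1$.
\end{proposition}

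\begin{proof}
Write $e=e_i$ and $r=r_i$. Near a general point of $D_i$,
\[
 G=-e\,\frac{\partial_zg\otimes\partial_wg}{g^2}+e\,\frac{\partial_z\partial_wg}{g}+\text{holomorphic}\,.
\]
Choose holomorphic frames $(a_j)$ and $(b_k)$ of the pullbacks of $TM$ and $T\overline M$ to $X$ with $\partial_zg(a_j)=\delta_{1j}$ and $\partial_wg(b_k)=\delta_{1k}$. The Levi form has constant rank near the point. So we can also arrange that the matrix of $\partial_z\partial_wg(a_j,b_k)$, $j,k\ge2$, equals $\operatorname{diag}(I_r,0)$ on $D_i$.

In these frames $G_{11}$ is a unit times $g^{-2}$, and all other entries are $O(1/g)$. Row and column operations with holomorphic coefficients clear the rest of the first row and column. They change the remaining block only by holomorphic terms, so this block becomes $(e/g)\operatorname{diag}(I_r,0)$ plus a holomorphic matrix. Clearing the next $r$ rows and columns in the same way gives
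\[
 G=U\cdot\operatorname{diag}\big(g^{-2},\,g^{-1}I_r,\,B\big)\cdot V\,,
\]
where $U$ and $V$ are holomorphic and invertible, and $B$ is a holomorphic square matrix of size $n-1-r$. Thus $m_i=r+2-\ord_{D_i}\det B$, and all assertions follow.
\end{proof}

As a first application we treat the one--dimensional case.

\begin{corollary}[Curves]\label{cor:curves}
If $n=1$ and $f$ is regular, then $M\cong\PP^1$.
\end{corollary}

\begin{proof}
Here $m_i=2$ for all $i$, so $\deg(-K)>0$ by \eqref{eq:classes}.
\end{proof}

\section{K\"ahler--Einstein surfaces}\label{sec:surfaces}

In this section $n=2$. We call the component $D_i$ \emph{of contact type} if $r_i=1$, and \emph{flat} if $r_i=0$. By Proposition \ref{prop:pole},
\begin{equation}\label{eq:contact}
 m_i=3\quad\text{if $D_i$ is of contact type.}
\end{equation}
For a flat component, Proposition \ref{prop:pole} gives only $m_i\le2$. Our main task is to prove equality. We begin with the geometry of flat components.

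\begin{lemma}[Flat components]\label{lem:flat}
Let $D_i$ be flat and let $(z^0,w^0)$ be a general point of $D_i$.
\begin{itemize}
\item[(a)] There are coordinates centred at $z^0$ and $w^0$ in which $D_i=\{z_1=w_1\}$.
\item[(b)] The germs $\{z_1=0\}$ and $\{w_1=0\}$ belong to irreducible compact curves $C$ and $C'$ with $C\times C'\subseteq D_i$.
\item[(c)] The classes $C$, $C'$, $L_i$ and $L_i'$ are positive multiples of each other and have self--intersection zero.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:divisor}(a) we can choose centred coordinates such that $D_i$ has the equation $g=z_1-u(z_2,w)$ with $u_{w_1}\ne0$. The kernels of $\partial_zg$ and $\partial_wg$ are spanned by $u_{z_2}\partial_{z_1}+\partial_{z_2}$ and $u_{w_1}\partial_{w_2}-u_{w_2}\partial_{w_1}$. On these vectors the Levi form has the value
\[
 u_{w_2}u_{z_2w_1}-u_{w_1}u_{z_2w_2}=-u_{w_1}^2\,\frac{\partial}{\partial z_2}\Big(\frac{u_{w_2}}{u_{w_1}}\Big)\,.
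\]
This vanishes, so the level curves of $w\mapsto u(z_2,w)$ do not depend on $z_2$. Hence $u=U(z_2,\beta(w))$ with $\beta(w):=u(0,w)$ and $\partial U/\partial\beta\neq0$. Solving $z_1=U(z_2,\beta)$ for $\beta$ gives an equation $\alpha(z)=\beta(w)$ of $D_i$ with $\alpha_{z_1}\ne0$. We take $\alpha$ and $\beta$ as the new first coordinates.

\smallskip

(b) Let $C$ be the component of $(D_i)_{w^0}$ through $z^0$, and let $C'$ be the component of $(D_i)^{z^0}$ through $w^0$. The irreducible surface $C\times C'$ has an open subset in $D_i$, and is therefore contained in $D_i$.

\smallskip

(c) Take a resolution $\widetilde D_i\to D_i$ and the Stein factorization $\widetilde D_i\to W\to\overline M$ of the second projection. Since $W$ is irreducible, the general fibres of $\widetilde D_i\to W$ are smooth irreducible curves in one connected family. For general $w$, the divisor $(D_i)_w$ is reduced by Lemma \ref{lem:divisor}(a), and its components are birational images of such fibres. They are thus numerically equivalent, so $L_i$ is a positive multiple of $C$. Likewise, $L_i'$ is a positive multiple of $C'$. In particular, $C$ and $C'$ are nef.

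Now regard both as curves on $M$. A common point would give a point of $\Delta$ in $C\times C'\subseteq D_i$. Hence $C\cdot C'=0$. By the Hodge index theorem, two nonzero nef classes with intersection number zero are proportional and have square zero.
\end{proof}

\begin{proposition}[Pole order along flat components]\label{prop:flat}
If $f$ is regular and $D_i$ is flat, then $m_i=2$.
\end{proposition}

\begin{proof}
Say $i=1$, and write $e=e_1$. Choose $(z^0,w^0)$, coordinates and curves $C,C'$ as in Lemma \ref{lem:flat}, such that $(z^0,w^0)$ lies on no other component of $D$. Near this point $h=(z_1-w_1)^e\exp\psi$ with $\psi$ holomorphic. Therefore
\[
 \det G=\frac{e\,\psi_{z_2w_2}}{(z_1-w_1)^2}+\text{holomorphic}\,,
\]
and $m_1=2$ unless $\psi_{z_2w_2}$ vanishes on $D_1$. We assume that it does vanish and derive a contradiction in three steps.

\smallskip

\emph{Step 1: a family of sections with fixed zeros.} Let $\nu\colon\widetilde C\to C$ be the normalization, and let $W$ be a small coordinate bidisk around $w^0$. On $\widetilde C\times W$, the section $h(\nu(x),w)$ vanishes to order exactly $e$ along $w_1=0$. We write
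\begin{equation}\label{eq:u}
 h(\nu(x),w)=w_1^e\,u(x,w)\,.
\end{equation}
For $w=(0,w_2)$, the factor $u(\,\cdot\,,w)$ is a holomorphic section of $\nu^*L$. Near $z^0$ it equals $\pm\exp\psi(0,z_2,0,w_2)$. By our assumption, this is the product of a nonvanishing function of $z_2$ and a nonvanishing function of $w_2$. As $\widetilde C$ is connected, the sections $u(\,\cdot\,,w)$, $w\in C'\cap W$, are nonzero multiples of each other. They thus have the same finite zero set $S\subseteq\widetilde C$.

\smallskip

\emph{Step 2: every $D_j$ with $L_j\cdot C>0$ is of contact type.} Let $L_j\cdot C>0$. Then $j\ne1$ by Lemma \ref{lem:flat}(c). For each $w\in C'\cap W$ the curve $(D_j)_w$ meets $C$, say in $\nu(x)$. Pull back a local equation of $D_j$ to $\widetilde C\times W$. Its germ at $(x,w)$ divides the left side of \eqref{eq:u}. It is not divisible by $w_1$, since otherwise $C\times C'\subseteq D_j$, whereas $(z^0,w^0)\notin D_j$. Hence it divides $u$, and so $x\in S$.

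Since $S$ is finite, one point $x$ occurs for infinitely many $w\in C'$. Consequently, $C'$ is a component of $(D_j)^{\nu(x)}$.

Suppose that $D_j$ is flat. Then the nef class $L_j'$ has square zero, so it has degree zero on every component of the effective divisor $(D_j)^{\nu(x)}\equiv L_j'$. In particular, $L_j'\cdot C'=0$. Applying Lemma \ref{lem:flat}(c) to $D_1$ and to $D_j$, we obtain $L_j\cdot C=0$, contrary to the choice of $j$.

\smallskip

\emph{Step 3: adjunction.} We have $L\cdot C>0$, so $L_j\cdot C>0$ for at least one $j$. Step 2, \eqref{eq:classes} and \eqref{eq:contact} now give
\[
 -K\cdot C=3\sum_jL_j\cdot C\ge3\,.
\]
On the other hand, $C^2=0$, so the adjunction formula yields $-K\cdot C=2-2p_a(C)\le2$. This is the desired contradiction.
\end{proof}

We can now classify all regular surfaces. We write $\kappa_{\PP^k}$ for the Fubini--Study form of $\PP^k$, normalized as in Section \ref{sec:domain}. Recall Calabi's rigidity theorem \cite{Ca}: two holomorphic immersions of a connected manifold into projective spaces which induce the same metric differ by a unitary map between their linear spans.

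\begin{theorem}[Regular surfaces]\label{thm:regular}
Let $n=2$ and let $f$ be regular. Then $(M,\kappa)$ is holomorphically isometric to
\[
 (\PP^2,\,e\,\kappa_{\PP^2})\qquad\text{or}\qquad(\PP^1,\,e_1\kappa_{\PP^1})\times(\PP^1,\,e_2\kappa_{\PP^1})
\]
with positive integers $e,e_1,e_2$. Accordingly, $f$ is unitarily equivalent to a Veronese or a Segre--Veronese embedding.
\end{theorem}

\begin{proof}
By \eqref{eq:contact} and Proposition \ref{prop:flat}, every $m_i$ is $2$ or $3$. By \eqref{eq:classes}, the class $-K-\varepsilon L$ is nef for small $\varepsilon>0$, so $-K$ is ample. Moreover, every curve $E$ has $L_i\cdot E\ge1$ for some $i$, whence $-K\cdot E\ge2$. Thus $M$ is a del Pezzo surface without $(-1)$--curves, that is, $\PP^2$ or $\PP^1\times\PP^1$.

It remains to determine $h$. The swap $(z,w)\mapsto(w,z)$ preserves $D$. So it permutes the components, and the image of $D_i$ has the classes $L_i$ and $L_i'$ interchanged.

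On $\PP^2$ no nonzero class has square zero, so all components are of contact type. By \eqref{eq:classes} there is only one, and $L_1=L_1'$ is the class of a line. Hence $h=q^e$ for a sesquilinear form $q$ on $\C^3$. Since $h$ is positive on $\Delta$, the form $q$ has constant argument there, and we may take it Hermitian and positive definite. This gives $\kappa=e\,\kappa_{\PP^2}$ in suitable coordinates.

On $\PP^1\times\PP^1$ the class $-K$ has bidegree $(2,2)$, so $m_i=3$ is impossible. All components are flat, with $L_i^2=0$. By \eqref{eq:classes} there are exactly two, with $L_1$ and $L_2$ of bidegree $(1,0)$ and $(0,1)$. As $L_i'$ is proportional to $L_i$, the swap preserves each component, so $L_i'=L_i$. Hence $h=q_1^{e_1}q_2^{e_2}$, with one sesquilinear form for each factor. As before, both forms may be taken positive definite.
\end{proof}

The main result of this section is an immediate consequence.

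\begin{theorem}[K\"ahler--Einstein surfaces in $\PP^N$]\label{thm:KEsurface}
Let $M$ be a connected compact complex surface and let $f\colon M\to\PP^N$ be a holomorphic immersion whose induced metric is Einstein. Then, for some $e\ge1$, the map $f$ is unitarily equivalent to the Veronese embedding of $\PP^2$ of degree $e$, or to the Segre--Veronese embedding of $\PP^1\times\PP^1$ of bidegree $(e,e)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:Einstein}, Theorem \ref{thm:regular} applies. In the second case $\lambda e_i=m_i=2$ gives $e_1=e_2$.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(a)] Every del Pezzo surface of degree at most six carries a K\"ahler--Einstein metric \cite{Ti}. By Theorem \ref{thm:KEsurface}, no positive multiple of this metric is induced by a holomorphic immersion into any $\PP^N$.
\item[(b)] If the Einstein constant is positive, compactness need not be assumed. By Hulin's theorem \cite{Hu1}, every germ of an Einstein submanifold of $\PP^N$ extends to a complete K\"ahler--Einstein manifold which is holomorphically and isometrically immersed in $\PP^N$. By Myers' theorem this manifold is compact. So the germ is part of one of the surfaces in Theorem \ref{thm:KEsurface}.
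\end{itemize}
\end{remark}

\section{Fixed point sets and toric manifolds}\label{sec:toric}

We return to arbitrary dimension and combine Theorem \ref{thm:regular} with Proposition \ref{prop:fixed}. We need the following consequence of the theorems of Matsushima \cite{Ma} and Bando and Mabuchi \cite{BM}.
\begin{itemize}
\item[(U)] On a Fano manifold $M$, any two K\"ahler--Einstein metrics with the same Einstein constant differ by an automorphism. If there is such a metric, every compact subgroup of $\Aut(M)$ preserves one of them.
\end{itemize}
So if one K\"ahler--Einstein metric is induced by $f$, we may compose $f$ with an automorphism and assume that a given compact group acts by isometries. This yields a purely algebraic obstruction.

\begin{corollary}[Fixed curves and surfaces]\label{cor:obstruction}
Let $M$ be a Fano manifold with a K\"ahler--Einstein metric induced by a holomorphic immersion into $\PP^N$, and let $\Gamma\subseteq\Aut(M)$ be a compact subgroup. Then every one--dimensional component of the fixed point set of $\Gamma$ is $\PP^1$, and every two--dimensional component is $\PP^2$ or $\PP^1\times\PP^1$.
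\end{corollary}

\begin{proof}
Use (U), Propositions \ref{prop:Einstein} and \ref{prop:fixed}, Corollary \ref{cor:curves} and Theorem \ref{thm:regular}.
\end{proof}

For toric manifolds, the fixed surfaces determine the whole variety. This rests on an elementary property of Delzant polytopes. It is close to known characterizations of products of simplices by their two--dimensional faces, see \cite{YM}, and we include a proof.

\begin{lemma}\label{lem:polytope}
Let $P$ be a Delzant polytope of dimension $n\ge2$ whose two--dimensional faces are all triangles or parallelograms. Then, in suitable lattice coordinates, $P$ is a product of dilated standard simplices.
\end{lemma}

\begin{proof}
Fix a vertex $v$. Choose lattice coordinates such that $v=0$ and the edges at $v$ run along the positive axes, with endpoints $v_i$ and lengths $c_i$. Exactly one facet $F_i$ contains $v_i$ but not $v$. It has an equation
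\[
 \frac{x_i}{c_i}+\sum_{j\ne i}a_{ij}x_j=1\,.
\]
Consider the face of $P$ in the $(x_i,x_j)$--plane. If it is a parallelogram, then $a_{ij}=0$ and $v_j\notin F_i$. If it is a triangle, then $a_{ij}=1/c_j$ and $v_j\in F_i$, so $F_i=F_j$. In this case the Delzant condition also gives $c_i=c_j$.

Write $i\sim j$ if $F_i=F_j$. Then $F_i$ has the equation $\sum_{j\sim i}x_j=c_i$. Hence the facets of $P$ which meet an edge at $v$ bound a product $Q(v)\supseteq P$ of dilated standard simplices. The polytopes $P$ and $Q(v)$ have the same two--dimensional faces through $v$.

Let $v'$ be a neighbour of $v$. Each edge of $P$ at $v'$ lies in one of these faces. So $P$ and $Q(v)$ have the same edges at $v'$. An endpoint of such an edge lies on $n$ facets of $Q(v)$. These are supported by facet hyperplanes of $P$, and since $P$ is simple, no other facet of $P$ passes through that point. In a product of simplices, every facet meets an edge at any given vertex. It follows that $Q(v')=Q(v)$.

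Thus $Q(v)$ does not depend on $v$. Every facet hyperplane of $P$ is therefore one of $Q(v)$, and $P=Q(v)$.
\end{proof}

We are ready for the main result of this section.

\begin{theorem}[Toric submanifolds]\label{thm:toric}
Let $M$ be a compact toric manifold of dimension $n$ and let $f\colon M\to\PP^N$ be a holomorphic immersion.
\begin{itemize}
\item[(a)] If $f$ is regular and $\kappa$ is invariant under the compact torus, then $M$ is a product of projective spaces.
\item[(b)] If $\Ric\kappa=\lambda\kappa$, then $(M,\kappa)$ is holomorphically isometric to
\[
 \prod_{j}\Big(\PP^{n_j},\,\frac{n_j+1}{\lambda}\,\kappa_{\PP^{n_j}}\Big)\,,\qquad\sum_jn_j=n\,.
\]
The numbers $(n_j+1)/\lambda$ are positive integers, and $f$ is unitarily equivalent to the corresponding Segre--Veronese embedding.
\end{itemize}
\end{theorem}

\begin{proof}
(a) We may assume that $n\ge2$. Let $P$ be the Delzant polytope of the ample bundle $L$. A two--dimensional face of $P$ corresponds to a toric surface in $M$, which is a component of the fixed point set of a compact subtorus. By Proposition \ref{prop:fixed} and Theorem \ref{thm:regular}, this surface is $\PP^2$ or $\PP^1\times\PP^1$. So the face is a triangle or a parallelogram. Now Lemma \ref{lem:polytope} shows that $M$ has the fan of a product of projective spaces.

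\smallskip

(b) We have $-K\equiv\lambda L$, and $-K$ is represented by the toric boundary. Hence $\lambda>0$ and $M$ is Fano. By (U) we may assume that $\kappa$ is invariant under the compact torus. Then $M=\prod_j\PP^{n_j}$ by Proposition \ref{prop:Einstein} and (a). The displayed metric is Einstein with constant $\lambda$, so by (U) it agrees with $\kappa$ up to an automorphism. Its coefficients are the degrees of $L$ on the factors. Calabi's rigidity theorem identifies $f$.
\end{proof}

The toric problem is often posed locally, as in \cite{MS1,MS2}. Theorem \ref{thm:toric} answers this version as well, with no assumption on the sign of the Einstein constant.

\begin{corollary}[Rotation invariant germs]\label{cor:local}
Suppose that a K\"ahler--Einstein metric near $0\in\C^n$ has a potential $\varphi$ depending only on $|z_1|^2,\dots,|z_n|^2$, and is induced by a holomorphic immersion $f$ into $\PP^N$. Then it is a germ of one of the metrics in Theorem \ref{thm:toric}(b).
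\end{corollary}

\begin{proof}
Choose a local lift of $f$ with $|f|^2=\exp\varphi$. This function is rotation invariant, so the Taylor coefficients of the lift are pairwise orthogonal. Hence only finitely many are nonzero, and up to a unitary map the components of $f$ are multiples of monomials, among them $1,z_1,\dots,z_n$. The germ is therefore an open piece of a projective toric variety $Y$ of dimension $n$. Let $\widetilde Y$ be the normalization of $Y$.

By Hulin's theorem \cite{Hu1}, the germ extends to a connected complete K\"ahler--Einstein manifold $\widehat M$ immersed in $\PP^N$. Its image lies in $Y$, and the immersion lifts to a locally injective holomorphic map $\widehat M\to\widetilde Y$. Since $\widetilde Y$ is normal of dimension $n$, the lift is locally biholomorphic. Its image $U$ is thus open, smooth, immersed in $\PP^N$, Einstein and complete.

Any point of $\widetilde Y$ can be joined to $U$ by a path of finite Fubini--Study length. By completeness, such a path cannot leave $U$. Hence $U=\widetilde Y$, and Theorem \ref{thm:toric}(b) applies.
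\end{proof}

The same method reaches beyond toric manifolds. Let $H$ be a simply connected complex semisimple group, $Q\subseteq H$ a parabolic subgroup, and $F$ a projective toric manifold with complex torus $T_F$. A homomorphism $\chi\colon Q\to T_F$ defines a \emph{homogeneous toric bundle} $H\times_QF$. This class contains nonhomogeneous K\"ahler--Einstein manifolds constructed by Koiso and Sakane \cite{KS}.

\begin{corollary}[Homogeneous toric bundles]\label{cor:bundles}
Suppose that $M=H\times_QF$ is Fano and carries a K\"ahler--Einstein metric induced by a holomorphic immersion into $\PP^N$. Then $M\cong H/Q\times F$ and $F$ is a product of projective spaces. In particular, $M$ is a flag manifold.
\end{corollary}

\begin{proof}
Let $T\subseteq Q$ be a maximal compact torus of $H$, and choose the simple roots so that $Q$ is standard. By (U) we may assume that $T$ and the compact part of $T_F$ act by isometries. The group $\{(t,\chi(t)^{-1}):t\in T\}$ fixes the fibre $F$ over the base point, and acts with nonzero weights on its normal bundle. By Proposition \ref{prop:fixed} and Theorem \ref{thm:toric}(a), $F$ is a product of projective spaces.

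Let $\alpha$ be a simple root which is not a root of the Levi factor of $Q$. Let $\ell_\alpha\cong\PP^1$ be the corresponding Schubert line in $H/Q$, and let $M_\alpha$ be its preimage in $M$. Now restrict $t$ to the identity component of $\ker\alpha$. The resulting subgroup fixes $M_\alpha$ pointwise. Its weights on the normal space at the base point come from roots which are not proportional to $\alpha$, and so are nonzero. Thus $M_\alpha$ is a component of its fixed point set.

The manifold $M_\alpha$ is toric and its metric is torus invariant. As before, it is a product of projective spaces, and its bundle map onto $\ell_\alpha$ must be the projection onto a factor. The fan of $M_\alpha$ has exactly two rays outside the hyperplane spanned by the fan of $F$. They are generated by $(0,1)$ and $(\pm\chi\circ\alpha^\vee,-1)$, and in a product they are opposite. Hence $\chi\circ\alpha^\vee$ is trivial. A character of $Q$ is determined by its values on these coroots, so $\chi$ is trivial.
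\end{proof}

\section{The inverse metric and homogeneity}

For the sphere, the linearising coordinate of \cite{HMRS} has the coordinate field $(1-zw)^2\partial_z$. This is a global holomorphic vector field for each $w$. Its analogue in higher dimension is furnished by $G^{-1}$, and leads to a criterion which needs no symmetry.

\begin{proposition}[A criterion for homogeneity]\label{prop:criterion}
Let $f$ be regular, and suppose that $m_i=r_i+2$ for every component $D_i$. Then $\Aut(M)$ acts transitively on $M$.
\end{proposition}

\begin{proof}
The meromorphic section $G^{-1}$ of $TM\boxtimes T\overline M$ is holomorphic on $\Omega$. By Proposition \ref{prop:pole}, it has no pole along any $D_i$. So it is holomorphic on $X$. Fix $w$ and contract $G^{-1}(\,\cdot\,,w)$ with the covectors at $w$. This produces global holomorphic vector fields on $M$, and they span the tangent space at the point $w$. Hence every orbit of $\Aut(M)$ is open.
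\end{proof}

We close with two remarks on the scope of our results.

\begin{remark}
\begin{itemize}
\item[(a)] By \eqref{eq:contact} and Proposition \ref{prop:flat}, the hypothesis of Proposition \ref{prop:criterion} holds for every regular surface. It can fail in dimension three. The flag manifold in $\PP^2\times\PP^2$ has $h=q_1q_2$, with $q_i$ pulled back from the $i$--th factor. Here $r_i=1$, but $m_i=\lambda=2$. A proof of the homogeneity conjecture in general will have to control such components, along which $G^{-1}$ has a pole.
\item[(b)] The proof of Proposition \ref{prop:flat} uses the compactness of $M$. We therefore make no claim about noncompact Einstein surfaces with $\lambda\le0$, apart from the rotation invariant case of Corollary \ref{cor:local}.
\end{itemize}
\end{remark}

\begin{thebibliography}{99}

\bibitem{ALZ} C. Arezzo, A. Loi and F. Zuddas, \emph{On homothetic balanced metrics}, Ann. Global Anal. Geom. 41 (2012), 473--491.

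\bibitem{BM} S. Bando and T. Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Algebraic Geometry, Sendai 1985, Adv. Stud. Pure Math. 10 (1987), 11--40.

\bibitem{Ca} E. Calabi, \emph{Isometric imbedding of complex manifolds}, Ann. of Math. 58 (1953), 1--23.

\bibitem{Ch} S.-S. Chern, \emph{Einstein hypersurfaces in a K\"ahlerian manifold of constant holomorphic curvature}, J. Differential Geom. 1 (1967), 21--31.

\bibitem{DS} A. J. Di Scala and M. Sombra, \emph{K\"ahler--Einstein toric submanifolds of the projective space}, preprint (2025).

\bibitem{Ha} J. Hano, \emph{Einstein complete intersections in complex projective space}, Math. Ann. 216 (1975), 197--208.

\bibitem{HMRS} M. Heins, A. Moucha, O. Roth and T. Sugawa, \emph{Peschl--Minda derivatives and convergent Wick star products on the disk, the sphere and beyond}, arXiv:2308.01101.

\bibitem{Hu1} D. Hulin, \emph{Sous-vari\'et\'es complexes d'Einstein de l'espace projectif}, Bull. Soc. Math. France 124 (1996), 277--298.

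\bibitem{Hu2} D. Hulin, \emph{K\"ahler--Einstein metrics and projective embeddings}, J. Geom. Anal. 10 (2000), 525--528.

\bibitem{KS} N. Koiso and Y. Sakane, \emph{Non-homogeneous K\"ahler--Einstein metrics on compact complex manifolds}, Lecture Notes in Math. 1201, Springer (1986), 165--179.

\bibitem{LZ} A. Loi and M. Zedda, \emph{K\"ahler immersions of K\"ahler manifolds into complex space forms}, Lect. Notes Unione Mat. Ital. 23, Springer (2018).

\bibitem{MS1} G. Manno and F. Salis, \emph{2-dimensional K\"ahler--Einstein metrics induced by finite dimensional complex projective spaces}, New York J. Math. 28 (2022), 420--432.

\bibitem{MS2} G. Manno and F. Salis, \emph{$\mathbb T^n$-invariant K\"ahler--Einstein manifolds immersed in complex projective spaces}, preprint (2024).

\bibitem{Ma} Y. Matsushima, \emph{Sur la structure du groupe d'hom\'eomorphismes analytiques d'une certaine vari\'et\'e k\"ahl\'erienne}, Nagoya Math. J. 11 (1957), 145--150.

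\bibitem{Sm} B. Smyth, \emph{Differential geometry of complex hypersurfaces}, Ann. of Math. 85 (1967), 246--266.

\bibitem{Ta} M. Takeuchi, \emph{Homogeneous K\"ahler submanifolds in complex projective spaces}, Japan. J. Math. 4 (1978), 171--219.

\bibitem{Ti} G. Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. 101 (1990), 101--172.

\bibitem{Ts} K. Tsukada, \emph{Einstein K\"ahler submanifolds with codimension 2 in a complex space form}, Math. Ann. 274 (1986), 503--516.

\bibitem{YM} L. Yu and M. Masuda, \emph{On descriptions of products of simplices}, Chinese Ann. Math. Ser. B 42 (2021), 777--790.

\end{thebibliography}

\end{document}
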